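\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}\newcommand{\HA}{\mathbb H}
\newcommand{\KK}{\mathbb K}\newcommand{\Ls}{\mathsf L}
\newcommand{\g}{\mathfrak g}\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\cd}{cd}\DeclareMathOperator{\hd}{hd}
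\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\title[The Hurwitz--Radon bound for discontinuous groups]{The Hurwitz--Radon bound for discontinuous groups of pseudo-Riemannian homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57S30, 22E40. Secondary: 19L20, 20J06, 53C30.}
\keywords{discontinuous group; proper action; Zariski-dense subgroup; cohomological dimension; Hurwitz--Radon number; Adams operation; Anosov subgroup.}

\begin{document}

\begin{abstract}
Let $X=G/H$ be a homogeneous space of reductive type. We ask how large the dimension of a discrete subgroup acting properly on $X$ can be, without assuming cocompactness, hyperbolicity or finite generation.

We prove an integrality theorem, valid for every $X$, that restricts the degrees in which such a group has homology. We apply it to fifteen classical families, including the space forms $SO(N,N)/SO(N-1,N)$. The resulting bound on Zariski-dense discontinuous groups is logarithmic in $N$, and for nine families it holds for all discontinuous groups. It equals a Hurwitz--Radon number for the families of complex type and in half of the remaining cases, and it never exceeds that number by more than $2$. Conversely, we construct Zariski-dense discontinuous groups whose dimension is within $1$ of that number, and equal to it for most $N$.
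\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G\supset H$ be real reductive algebraic groups, with $H$ non-compact, and let $X=G/H$. This article concerns two problems.

\begin{problem}\label{prob:1}
How large can the dimension of a discontinuous group for $X$ be?
\end{problem}

\begin{problem}\label{prob:2}
How large can it be if the group is Zariski-dense in $G$? In particular, when can it exceed $2$?
\end{problem}

By a \emph{discontinuous group} we mean a torsion-free discrete subgroup $\Gamma$ of $G$ acting properly on $X$. Kannaka and Kobayashi \cite[Sect.~5.5]{KK} denote the two maximal cohomological dimensions by $\delta(X)$ and $\delta_Z(X)$, and ask for effective bounds on them. The second part of Problem~\ref{prob:2} is Problem~1.2 of their article. They answer it for a finite list of spaces by constructing examples of dimension $6$.

The only general upper bound known to us is Kobayashi's inequality \cite{Ko89}
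\[
\cd_\R(\Gamma)\le d(X):=\dim G/K-\dim H/(H\cap K),
\]
where equality means that $\Gamma\backslash X$ is compact. The homotopy-theoretic obstruction of Kassel--Morita--Tholozan \cite{KMT} excludes equality for many $X$, but does not say how far below $d(X)$ the truth lies.

More is known for special groups. For fifteen families of spaces, Kannaka and Tojo \cite{KaTo} showed that the semisimple \emph{Lie} groups without compact factors that act properly are the groups $Spin(n,1)$ with $n$ at most a Hurwitz--Radon number. For \emph{Anosov} subgroups, there are dimension bounds linear in the size of the matrices \cite{CT,KT}, and parity arguments which in certain sizes leave only free groups and surface groups \cite{Ts,Dey,DGR}. See also \cite{ER} on transverse spheres in flag manifolds, and the recent preprint \cite{Li}.

We show that the Hurwitz--Radon number also governs arbitrary discrete groups. We measure a group by an integral version $\cd^\circ$ of the cohomological dimension (Definition~\ref{def:cd}), and write $\delta^\circ(X)$ and $\delta_Z^\circ(X)$ for the corresponding maxima. For a group of type $FP_\infty$, all Betti numbers vanish above degree $\cd^\circ$. One has $\cd^\circ=\cd_\R$ for Poincar\'e duality groups and for all groups constructed in this article. Let $\rho(N)$ be the Hurwitz--Radon number.

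\begin{theorem}[see Theorems~\ref{thm:upper} and~\ref{thm:lower}]\label{thm:intro}
\leavevmode
\begin{enumerate}
\item For the indefinite K\"ahler space $X=SU(N,N)/U(N-1,N)$, where $d(X)=2N$, we have
\[\delta^\circ(X)=2\ord_2(N)+2.\]
\item For the space form $X=SO(N,N)/SO(N-1,N)$ with $N$ even, where $d(X)=N$, we have
\[\rho(N)\le\delta^\circ(X)\le\rho(N)+2.\]
The first inequality is an equality if $16\nmid N$ or if $\ord_2(N)\equiv0,3\bmod4$.
\item If $N$ is not a power of $2$, both statements hold for $\delta^\circ_Z(X)$ as well.
\end{enumerate}
\end{theorem}

We obtain such results for all fifteen families. The upper bounds come from the following theorem, in which $\g=\mathfrak k+\p$ is a Cartan decomposition compatible with $H$.

\begin{theorem}[see Theorem~\ref{thm:K}]\label{thm:introK}
Let $X=G/H$ be any homogeneous space of reductive type, and let $E^\pm$ be complex $K$-modules of dimension $M$. Suppose that an odd, continuous, $K$-equivariant map $\p\to\Hom(E^-,E^+)$ takes invertible values outside $\Ad(K)(\p\cap\mathfrak h)$. Then every discontinuous group $\Gamma$ for $X$ satisfies
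\[\cd^\circ(\Gamma)\le2\ord_2(M)+2.\]
\end{theorem}

The method also applies to Anosov subgroups.

\begin{corollary}\label{cor:anosov}
Let $\Gamma$ be a torsion-free $P_N$-Anosov subgroup of $SL(2N,\C)$, for instance a Borel Anosov subgroup. Then
\[
H^j(\Gamma;\Q)=0\quad\text{and}\quad\Hom(\check H^{j-1}(\partial\Gamma;\Z),\Z)=0\qquad\text{for }j>2\ord_2(N)+3.
\]
For $P_N$-Anosov subgroups, this range is optimal for every $N$.
\end{corollary}

\begin{remark}
Our results fall short of a complete determination of $\delta(X)$ and $\delta_Z(X)$ for these families in three respects.
\begin{enumerate}
\item The upper bounds concern $\cd^\circ$. We do not exclude a group with larger $\cd_\R$, whose top cohomology is, for example, infinitely divisible by $2$.
\item In two residue classes a gap of $1$ or $2$ remains. We close it only for fundamental groups of closed aspherical manifolds.
\item When $N$ is a power of $2$, our Zariski-dense examples may miss the bound by one more.
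\end{enumerate}
\end{remark}

The idea of the proof is as follows. A homology class of $\Gamma$ gives a class $z$ in $K$-theory. The square $z\times z$ lives on the space of pairs of points of $G/K$ modulo $\Gamma$, where its support is not compact. Properness of the action on $X$ supplies a class that cuts the support down to a neighborhood of the diagonal, compatibly with the exchange of the two points. Pushing the product onto the diagonal gives a new class, whose leading term in degree $j$ is $2M/2^{\lceil j/2\rceil}$ times that of $z$. Since the construction can be repeated, this number must be an integer.

The use of $2$-adic integrality in $K$-theory goes back to the non-embedding theorems of Atiyah--Hirzebruch \cite{AH}, and to Adams--Atiyah \cite{AA} and Atiyah \cite{At}. Its relevance to compact quotients was shown in \cite{KMT}. What the iteration adds is that no sphere or manifold has to be found inside $\Gamma$ or its boundary. The lower bounds rest on the bending theorem of \cite{KK} and on Kassel's stability theorem \cite{Ka12}.

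Section~\ref{sec:results} states the results. Section~\ref{sec:int} proves the integrality theorem and two variants. Section~\ref{sec:classical} contains the linear algebra of the classical groups, and Section~\ref{sec:proofs} completes the proofs.

\subsection*{Notation and Conventions}
\begin{itemize}
\item $\ord_2$ is the $2$-adic valuation. If $\ord_2M=4a+b$ with $0\le b\le3$, then $\rho(M)=8a+2^b$.
\item $K$ is the maximal compact subgroup of $G$ with Lie algebra $\mathfrak k$, and $\mu$ is the Cartan projection.
\item $C_2=\{1,\tau\}$ is the group of order $2$, and $\Ls$ is its sign representation.
\item $KU$ and $KO$ denote representable complex and real $K$-theory. We write $\ch_k$ for the component of degree $2k$ of the Chern character.
\item $\hd_{\F_2}$ is the homological dimension over $\F_2$.
\end{itemize}

\section{Dimension of discontinuous groups}\label{sec:results}

In this section we define $\cd^\circ$, list the spaces to be considered, and give our answers to Problems~\ref{prob:1} and~\ref{prob:2}.

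\subsection{The invariants $\delta^\circ(X)$ and $\delta^\circ_Z(X)$}

For a $\Gamma$-set $S$, let $\Z[S]$ be the permutation module and $\Z^S$ its dual.

\begin{definition}\label{def:cd}
We denote by $\cd^\circ(\Gamma)$ the supremum of the integers $j$ such that the pairing
\begin{equation}\label{eq:pairing}
H^j(\Gamma;\Z[S])\times H_j(\Gamma;\Z^S)\to\Z
\end{equation}
is non-zero for some $\Gamma$-set $S$. We let $\delta^\circ(X)$ be the maximum of $\cd^\circ(\Gamma)$ over all discontinuous groups for $X$, and $\delta_Z^\circ(X)$ the maximum over the Zariski-dense ones (zero if there are none).
\end{definition}

\begin{lemma}\label{lem:cd}
\leavevmode
\begin{enumerate}
\item $\cd^\circ(\Gamma)\le\cd_\R(\Gamma)$ and $\cd^\circ(\Gamma)\le\hd_{\F_2}(\Gamma)$.
\item If $\Gamma$ is of type $FP_\infty$ and $j>\cd^\circ(\Gamma)$, then $H^j(\Gamma;\Q)=0$ and $\Hom(H^j(\Gamma;\Z\Gamma),\Z)=0$.
\item $\cd^\circ(\Gamma\times\Z^e)\ge\cd^\circ(\Gamma)+e$.
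\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pairing extends to real coefficients, which gives the first inequality. If $H_j(\Gamma;\F_2^S)=0$, then $H_j(\Gamma;\Z^S)$ is $2$-divisible by the Bockstein sequence, so \eqref{eq:pairing} vanishes.

(2) Use a resolution by finitely generated free modules. The cochain complex with coefficients in $\Z[S]$ is free over $\Z$, and its dual is the chain complex with coefficients in $\Z^S$. Hence $H_j(\Gamma;\Z^S)$ surjects onto $\Hom(H^j(\Gamma;\Z[S]),\Z)$. Take for $S$ a point, or $\Gamma$.

(3) Take cross products with the fundamental classes of the torus.
\end{proof}

Thus a group of type $FP_\infty$ with $\cd_\R(\Gamma)=d$ has $\cd^\circ(\Gamma)=d$ as soon as its $d$-th Betti number is non-zero, or $H^d(\Gamma;\Z\Gamma)$ has a non-zero homomorphism to $\Z$.

\subsection{List of spaces}

Table~\ref{tab:X} lists the families of Kannaka--Tojo \cite{KaTo}; see also \cite[Sect.~5.5]{KK}. We attach to each a field $\KK$ and two integers $M$ and $e$.

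\begin{table}[ht]
\footnotesize
\begin{tabular}{c|c|c|c|c|c}
Type&$G$&$H$&$\KK$&$M$&$e$\\\hline
I&$SU(N,N)$&$S(U(p,p+1)\times U(N-p,N-p-1))$&$\C$&$N$&$0$\\\hline
I&$SO(N,N)$&$SO(p,p+1)\times SO(N-p,N-p-1)$&$\R$&$N$&$0$\\\hline
I&$SO(4N,\C)$&$SO(2p+1,\C)\times SO(4N-2p-1,\C)$&$\R$&$4N$&$1$\\
&&$SO(2N+1,2N-1)$&&&\\\hline
I&$SO^*(4N)$&$SO^*(4p+2)\times SO^*(4N-4p-2)$&$\R$&$4N$&$2$\\
&&$U(N+1,N-1)$&&&\\\hline
I&$Sp(N,N)$&$Sp(p,p+1)\times Sp(N-p,N-p-1)$&$\R$&$8N$&$4$\\\hline
I&$Sp(N,\C)$&$Sp(N-1,\C)$&$\R$&$8N$&$5$\\\hline
I&$Sp(N,\R)$&$Sp(N-1,\R)$&$\R$&$8N$&$6$\\\hline
II&$SL(2N,\C)$&$SL(2p+1,\C)\times SL(2N-2p-1,\C)$&$\C$&$2N$&$1$\\
&&$SU(N+1,N-1)$&&&\\\hline
II&$SL(2N,\HA)$&$SL(2p+1,\HA)\times SL(2N-2p-1,\HA)$&$\R$&$8N$&$3$\\
&&$Sp(N+1,N-1)$&&&\\\hline
II&$SL(2N,\R)$&$SL(2p+1,\R)\times SL(2N-2p-1,\R)$&$\R$&$16N$&$7$\\
&&$SO(N+1,N-1)$&&&
\end{tabular}
\medskip
\caption{The spaces $X=G/H$. Here $0\le p<N$.}\label{tab:X}
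\end{table}

With $\nu=\ord_2M$, put
\begin{gather*}
\rho_\C(M)=\rho_\C^+(M)=2\nu+2,\qquad \rho_\R(M)=\rho(M),\\
\rho_\R^+(M)=\begin{cases}\min(2^\nu,2\nu+1)&(\nu\text{ even}),\\ \min(2^\nu,2\nu+2)&(\nu\text{ odd}),\end{cases}
\end{gather*}
and define
\[\rho(X)=\rho_\KK(M)-e,\qquad\rho^+(X)=\rho^+_\KK(M)-e.\]
The number $\rho(X)$ is the one called $\rho(\g,\iota)$ in \cite{KK,KaTo}. We have $\rho^+(X)=\rho(X)$, except when $\KK=\R$, $\nu\ge5$ and $\nu\equiv1$ or $2\bmod4$. In these two cases the difference is $2$ and $1$, respectively.

\subsection{Answers to Problems~\ref{prob:1} and~\ref{prob:2}}

\begin{theorem}\label{thm:upper}
Let $X$ be in Table~\ref{tab:X}, and let $\Gamma$ be a discontinuous group for $X$. In Type~II, assume that $\Gamma$ is Zariski-dense.
\begin{enumerate}
\item Every subgroup $\Gamma'$ of $\Gamma$ satisfies $\cd^\circ(\Gamma')\le\rho^+(X)$.
\item If $\Gamma$ contains the fundamental group of a closed aspherical smooth manifold $W$, then $\dim W\le\rho(X)$.
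\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $X$ be in Table~\ref{tab:X}, with $n=\rho(X)\ge2$.
\begin{enumerate}
\item $\delta^\circ(X)\ge n$ and $\delta^\circ_Z(X)\ge n-1$.
\item If $N$ is not a power of $2$, then $X$ has a Zariski-dense discontinuous group isomorphic to a cocompact lattice of $Spin(n,1)$. Hence $\delta_Z^\circ(X)\ge n$.
\end{enumerate}
\end{theorem}

The inequality $\delta^\circ(X)\ge n$ is a consequence of \cite{KaTo}. The lower bounds hold equally for $\delta(X)$ and $\delta_Z(X)$.

\begin{corollary}\label{cor:two}
A space $X$ in Table~\ref{tab:X} has a Zariski-dense discontinuous group $\Gamma$ with $\cd^\circ(\Gamma)>2$ if and only if $\rho(X)\ge3$.
\end{corollary}

\begin{example}
\leavevmode
\begin{enumerate}
\item For $X=SO(8k,8k)/SO(8k-1,8k)$ with $k\ge3$ odd, we get $\delta_Z^\circ(X)=\delta^\circ(X)=8$, whereas $d(X)=8k$.
\item Zariski-density cannot be dropped in Type~II. For $N\ge3$ odd, the space $X=SL(2N,\C)/SU(N+1,N-1)$ has $\delta_Z^\circ(X)=3$. A generic $N$-dimensional subspace of a Cartan subspace acts properly on $X$, so $\delta^\circ(X)\ge N$. Thus $\delta^\circ-\delta_Z^\circ$ is unbounded, even among symmetric spaces that have Zariski-dense discontinuous groups.
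\end{enumerate}
\end{example}

For space forms of arbitrary signature we obtain a condition of Hopf--Stiefel type.

\begin{theorem}\label{thm:spaceform}
Let $X=SO(p,q+1)/SO(p,q)$ with $p>q$, and let $k\ge p-q$ be an integer such that $\binom{q+k}{k}$ is odd. Then $\hd_{\F_2}(\Gamma)\le k$ for every discontinuous group $\Gamma$ for $X$. In particular, $\delta^\circ(X)=2\lfloor p/2\rfloor$ if $q=1$, and $\delta^\circ(X)=4\lfloor p/4\rfloor$ if $q=3$.
\end{theorem}

\section{An integrality theorem for discrete subgroups}\label{sec:int}

In this section the subgroup $H$ plays no role. We fix a linear reductive group $G=K\exp\p$ and an open cone $\Omega\subset\p$ invariant under $K\times C_2$, where $\tau$ acts by $-1$.

\subsection{Statements}

\begin{definition}
A discrete subgroup $\Gamma$ of $G$ is \emph{$\Omega$-divergent} if, for every compact set $C\subset G$, the set $\{v\in\p\smallsetminus\Omega\mid\exp v\in C\Gamma C\}$ is bounded.

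A \emph{symbol} is a continuous $(K\times C_2)$-equivariant map $\sigma\colon\p\to\Hom(E^-,E^+)$, where $E^\pm$ are finite-dimensional $(K\times C_2)$-modules, both real or both complex. We put
\[\chi(\sigma)=\tr(\tau|E^+)-\tr(\tau|E^-).\]
We call $\sigma$ \emph{odd} if $\tau$ acts on $E^\pm$ by $\pm1$, so that $\sigma(-v)=-\sigma(v)$.
\end{definition}

In the following three theorems, $\Gamma$ is a torsion-free $\Omega$-divergent subgroup.

\begin{theorem}\label{thm:K}
Let $\sigma$ be a symbol that is invertible on $\Omega$. Suppose that the pairing \eqref{eq:pairing} is non-zero in degree $j$ for some $S$.
\begin{enumerate}
\item $2^{\lceil j/2\rceil}$ divides $\chi(\sigma)$.
\item If $\sigma$ is real and $j\equiv2\bmod4$, then $2^{j/2+1}$ divides $\chi(\sigma)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:mod2}
Let $\sigma$ be a real odd symbol that is injective on $\Omega$, with $\dim E^-=r\le p=\dim E^+$. If $k>p-r$ and $\binom{r+k-1}{k}$ is odd, then $\hd_{\F_2}(\Gamma)\le k$.
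\end{theorem}

\begin{theorem}\label{thm:KO}
Let $\sigma$ be a real odd symbol that is invertible on $\Omega$, with $\dim E^\pm=M$. If $\Gamma$ is the fundamental group of a closed aspherical smooth manifold $W$, then $\dim W\le\rho(M)$.
\end{theorem}

The main point is Theorem~\ref{thm:K}. Theorem~\ref{thm:KO} is closer in spirit to \cite{KMT,ER}.

\subsection{Proof of Theorem~\ref{thm:K}}

We complexify $\sigma$ if it is real. The proof has five steps.

\subsection*{Step 1 (Homology as cohomology with supports)}

Let $n=\dim G/K$, and let $\epsilon\in\{0,1\}$ be the parity of $j$. Put
\[
Y_0=\Gamma\backslash G/K,\quad Y=\Gamma\backslash(S\times G/K),\quad T_0=TY_0\times\R^\epsilon,\quad T=TY\times\R^\epsilon .
\]
Then $T\to T_0$ is a covering with fiber $S$. Call a subset of $T$ \emph{small} if it is the preimage of a compact subset of $T_0$. For a cohomology theory $h$, put
\[h_\Phi(T)=\varinjlim_{A\text{ small}}h(T,T\smallsetminus A).\]
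When $S$ is a point, this is the theory with compact supports.

The manifold $T_0$ is an orientable $K(\Gamma,1)$ of dimension $2n+\epsilon$. For $R=\Z$ or $\Q$, Poincar\'e duality gives
\begin{equation}\label{eq:PD}
H^{2k}_\Phi(T;R)=H_c^{2k}(T_0;R^S)=H_j(\Gamma;R^S),\qquad 2k:=2n+\epsilon-j.
\end{equation}
Since $j\le n$, we may assume $k\ge1$.

Fix $u\in H^j(\Gamma;\Z[S])$ and $h\in H_j(\Gamma;\Z^S)$ with $\langle u,h\rangle\ne0$. For $z\in KU_\Phi(T)$, the class $k!\ch_k(z)$ is an integral polynomial in the Chern classes. Hence
\begin{equation}\label{eq:den}
k!\,\langle u,\ch_k(z)\rangle\in\Z\qquad\text{for all }z\in KU_\Phi(T).
\end{equation}
On the other hand, $T$ is finite-dimensional, so $h$ is pulled back from a finite skeleton of the Eilenberg--MacLane space $K(\Z,2k)$. On a finite complex the Chern character is rationally surjective. So there are $z_0\in KU_\Phi(T)$ and an integer $m_0\ne0$ with
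\begin{equation}\label{eq:z0}
\ch(z_0)=m_0h.
\end{equation}

\subsection*{Step 2 (The space of pairs)}

Write points of $T$ as $(y,a,s)$, with $a\in T_yY$ and $s\in\R^\epsilon$. Let $\mathcal N\to T$ be the pull-back of $TY\oplus TY\oplus\R^\epsilon$, with fiber coordinates $(v,a',s')$ and with $\tau$ acting by $-1$ on the fibers. Define $\pi_\pm\colon\mathcal N\to T$ by
\[
\pi_\pm(y,a,s;v,a',s')=(\exp_y(\pm v),\ a\pm a',\ s\pm s'),
\]
where $a\pm a'$ is carried along the geodesic by parallel transport. Then $\pi_+\circ\tau=\pi_-$, and both maps are the identity on the zero section.

The bundle $TY$ is associated with the $K$-module $\p$. So the condition $v\in\Omega$ defines an open subset $\mathcal N_\Omega$ of $\mathcal N$. Likewise $E^\pm$ define $C_2$-vector bundles on $\mathcal N$, and $\sigma(v)$ is an equivariant morphism between them. It defines a class
\[[\sigma]\in KU_{C_2}(\mathcal N,\mathcal N_\Omega).\]

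\begin{lemma}\label{lem:support}
If $A$ is small, then $(\pi_+^{-1}A\cap\pi_-^{-1}A)\smallsetminus\mathcal N_\Omega$ lies in a disc bundle of finite radius over a small set.
\end{lemma}

\begin{proof}
Take a point of this set, and represent $y$ by $gK$ and $v$ by an element of $\p$. There is a compact set $C\subset G$, depending only on $A$, with $g\exp(\pm v)\in\Gamma C$. Then $\exp(2v)\in C^{-1}\Gamma C$ and $2v\notin\Omega$, so $v$ is bounded. It follows that $y$ lies over a compact subset of $Y_0$. Finally, $a\pm a'$ and $s\pm s'$ are bounded because $A$ is small.
\end{proof}

This is the only place where the divergence of $\Gamma$ is used.

\subsection*{Step 3 (An operation on $KU_\Phi(T)$)}

Let $z\in KU(T,T\smallsetminus A)$ with $A$ small. The product $\pi_+^*z\cdot\pi_-^*z$ has a $C_2$-equivariant refinement $P(z)$, supported in $\pi_+^{-1}A\cap\pi_-^{-1}A$. It is the pull-back of the external square of $z$, with $\tau$ exchanging the factors. (The class $z$ is pulled back from a finite complex, so the construction of \cite{At} applies.)

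An equivariant class on the trivial $C_2$-space $T$ has the form $x_++x_-\Ls$. We call $x_+-x_-$ its \emph{trace}, and $x_++x_-$ its \emph{underlying class}. Both are multiplicative. The trace of $P(z)|_T$ is the Adams operation $\psi^2z$, see \cite{At}.

By Lemma~\ref{lem:support}, the product $P(z)[\sigma]$ is supported in a disc bundle over a small set $A'$. Use the coordinates $(v,a')$ to regard $\mathcal N$ as the complex vector bundle $TY\otimes\C\otimes\Ls$ over $T\times\R^\epsilon$, where the last factor has coordinate $s'$. Let $\lambda$ be its Thom class. The equivariant Thom isomorphism \cite{Se} gives
\begin{equation}\label{eq:thom}
P(z)[\sigma]=\lambda\cdot\xi,
\end{equation}
where $\xi$ is an equivariant class on $T\times\R^\epsilon$ supported in $A'\times[-R,R]^\epsilon$ for some $R$. Write
\[\xi|_{s'=0}=x_++x_-\Ls,\qquad x_\pm\in KU_\Phi(T).\]
If $\epsilon=1$, then $x_++x_-=0$. Indeed, after forgetting the action we may move the slice $s'=0$ to $s'=R+1$, which misses the support. We define
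\[
B(z)=\begin{cases}x_+-x_-&(\epsilon=0),\\ x_+&(\epsilon=1).\end{cases}
\]
In both cases the trace of $\xi|_{s'=0}$ is $2^\epsilon B(z)$.

Restrict \eqref{eq:thom} to $T$ and take traces. The trace of $\lambda|_T$ is the bundle $\Lambda=\bigoplus_i\bigwedge^i(TY\otimes\C)$, of rank $2^n$. The trace of $[\sigma]|_T$ is a virtual bundle $F$ of rank $\chi(\sigma)$. We obtain
\[2^\epsilon\,\Lambda\cdot B(z)=F\cdot\psi^2z.\]
Therefore $\ch B(z)=\beta(\ch z)$, where $\beta$ is the linear operator on $H_\Phi^{\mathrm{even}}(T;\Q)$ given by
\[
\beta(c)=2^{l-\epsilon}\,\frac{\ch F}{\ch\Lambda}\,c\qquad\text{for }c\in H_\Phi^{2l}(T;\Q).
\]
This operator is triangular with respect to the degree. Its diagonal block in degree $2l$ is the scalar $b_l=2^{l-n-\epsilon}\chi(\sigma)$. By \eqref{eq:PD},
\[b:=b_k=\chi(\sigma)/2^{\lceil j/2\rceil}.\]

\subsection*{Step 4 (Proof of (1))}

By \eqref{eq:z0} and triangularity, $\ch_k(B^i(z_0))=b^im_0h$. So \eqref{eq:den} gives $k!\,m_0\langle u,h\rangle\,b^i\in\Z$ for all $i\ge0$. Hence the rational number $b$ is an integer.

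\subsection*{Step 5 (Proof of (2))}

Now $\epsilon=0$. Suppose for a contradiction that $b$ is odd. The numbers $b_l=2^{l-k}b$, $0\le l\le n$, are distinct, so $\beta$ is diagonalizable. Let $\pr$ be the projection onto its $b$-eigenspace $\mathcal E$. The polynomial
\[f(t)=\prod_{l>k}(t-2^{l-k}b)\prod_{l<k}(2^{k-l}t-b)=\sum_if_it^i\]
has integer coefficients, $f(b)$ is odd, and $f(\beta)=f(b)\pr$. Put $Q(z)=\sum_if_iB^i(z)$. Then $\ch Q(z)=f(b)\pr(\ch z)$.

The Chern character of the complexification of a real class lies in degrees divisible by $4$. This applies to $F$, $\Lambda$ and the class underlying $[\sigma]$. Hence $\beta$ preserves the degree modulo $4$. It follows that $\mathcal E$ lies in degrees $\equiv2k$, and that $\pr$ vanishes in degrees $\equiv2k+2\bmod4$.

Let $z$ satisfy $\ch z\in\mathcal E$, and forget the action in \eqref{eq:thom}:
\[\pi_+^*z\cdot\pi_-^*z\cdot[\sigma]=\lambda\cdot(x_++x_-).\]
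The Chern character of the left-hand side lies in degrees divisible by $4$. That of $\lambda$ is, up to sign, the cohomological Thom class, of degree $2n$, divided by the Todd class of $TY\otimes\C$. This Todd class also lies in degrees divisible by $4$. So $\ch(x_++x_-)$ lies in degrees $\equiv2n\equiv2k+2\bmod4$, where we used $j\equiv2\bmod4$. It is therefore killed by $\pr$, and
\[\pr(\ch x_+)=\tfrac12\pr(\ch B(z))=\tfrac b2\ch z.\]
Thus the class $z'=Q(x_+)\in KU_\Phi(T)$ satisfies
\[\ch z'=\tfrac12\,bf(b)\ch z\in\mathcal E,\]
and $bf(b)$ is odd. Start from $z=Q(z_0)$, for which $\ch_k(z)=f(b)m_0h$, and repeat the passage from $z$ to $z'$. This contradicts \eqref{eq:den}, and Theorem~\ref{thm:K} is proved.\qed

\subsection{Proof of Theorem~\ref{thm:mod2}}

We use cohomology with coefficients in $\F_2$. We repeat Step~2 with $T=Y$, $\mathcal N=TY$ and $\pi_\pm(y,v)=\exp_y(\pm v)$. Lemma~\ref{lem:support} still holds. The equivariant cohomology of $Y$ with small supports is $H_\Phi^*(Y)[w]$, where $w=w_1(\Ls)$.

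Let $z\in H_\Phi^{n-j}(Y)=H_j(\Gamma;\F_2^S)$. Its equivariant external square $P(z)$ restricts on $Y$ to $\sum_iw^{n-j-i}Sq^iz$, see \cite{SE}.

Let $\kappa$ be the $k$-th equivariant Stiefel--Whitney class of $E^+-E^-$. On $\mathcal N_\Omega$ this virtual bundle is the cokernel of $\sigma$, of rank $p-r<k$. So $\kappa$ lifts to $H^k_{C_2}(\mathcal N,\mathcal N_\Omega)$. The coefficient of $w^k$ in $\kappa|_Y$ is that in $(1+w)^{-r}$, which is $1$ by assumption.

By Lemma~\ref{lem:support}, $P(z)\kappa$ is the Thom class of $TY\otimes\Ls$ times some $\xi\in H_\Phi^*(Y)[w]$. Restricting to $Y$ gives
\[(w^n+\cdots)\,\xi=(z\,w^{n-j}+\cdots)(w^k+\cdots),\]
where the dots stand for lower powers of $w$. If $j>k$, the right-hand side has degree less than $n$ in $w$. This forces $\xi=0$, and then $z=0$.

So $H_j(\Gamma;\F_2^S)=0$ for all $j>k$ and all $S$. The number $d=\hd_{\F_2}(\Gamma)$ is at most $n$, and the functor $H_d(\Gamma;-)$ is left exact and non-zero on $\F_2\Gamma$-modules. Every such module embeds in $\F_2^S$, with $S$ its dual space. Hence $d\le k$.\qed

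\subsection{Proof of Theorem~\ref{thm:KO}}

Let $d=\dim W$, and choose a continuous equivariant map $\phi\colon\widetilde W\to G/K$. For $x,x'\in\widetilde W$, write the midpoint of $\phi(x)$ and $\phi(x')$ as $gK$ with $g\in\exp\p$, and write $\phi(x)=g\exp(v)K$ with $v=v(x,x')\in\p$. Then $v(x',x)=-v(x,x')$. As in Lemma~\ref{lem:support}, $v\in\Omega$ outside the set $\Delta_R$ of pairs at distance at most $R$, for some $R$. So $\sigma(v)$ defines a class in $KO_{C_2}(\widetilde W\times\widetilde W)$ supported in $\Delta_R$. Its restriction to the diagonal is $M(1-\Ls)$.

The group $\Gamma$ acts freely on the symmetric square of $\widetilde W$, and $\widetilde W$ is contractible. Hence there is a symmetric $\Gamma$-equivariant map $m\colon\widetilde W\times\widetilde W\to\widetilde W$ with $m(x,x)=x$. It is proper on $\Delta_R$, by cocompactness. Let $D\subset\widetilde W$ be an open disc, and let $u\in KO^d_c(D)$ be the generator, extended by zero. Then $\alpha=m^*u\cdot[\sigma]$ has compact support, and restricts to $M(1-\Ls)u$ on the diagonal.

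The open embeddings $D\subset\widetilde W$ and $D\times D\subset\widetilde W\times\widetilde W$ are equivariant homotopy equivalences. By equivariant Atiyah duality \cite[III.5]{LMS}, they induce isomorphisms on $KO_{C_2}$ with compact supports. So $\alpha$ comes from $D\times D\cong\R^d\times(\R^d\otimes\Ls)$, and $M(1-\Ls)$ is the restriction to the origin of a compactly supported class on $\R^d\otimes\Ls$. Therefore $M(1-\Ls)$ vanishes in $KO_{C_2}(S^{d-1})=KO(\R P^{d-1})$. By Adams' computation of this group \cite[Thm.~7.4]{Ad}, that is equivalent to $d\le\rho(M)$.\qed

\medskip
We record the form in which these results will be used.

\begin{corollary}\label{cor:bound}
Let $\sigma$ be an odd symbol over $\KK=\R$ or $\C$ that is invertible on $\Omega$, with $\dim E^\pm=M$. Let $\Gamma$ be torsion-free and $\Omega$-divergent. Then $\cd^\circ(\Gamma)\le\rho^+_\KK(M)$. If $\Gamma$ is the fundamental group of a closed aspherical smooth manifold $W$, then $\dim W\le\rho_\KK(M)$.
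\end{corollary}

\begin{proof}
Let $\nu=\ord_2M$. Since $\chi(\sigma)=2M$, Theorem~\ref{thm:K}~(1) gives $\cd^\circ(\Gamma)\le2\nu+2$. This proves both statements for $\KK=\C$, because $\cd^\circ(\pi_1W)=\dim W$.

Let $\KK=\R$. If $\nu$ is even, Theorem~\ref{thm:K}~(2) excludes the value $2\nu+2$. By Lucas' theorem $\binom{M+2^\nu-1}{2^\nu}$ is odd, so Theorem~\ref{thm:mod2} and Lemma~\ref{lem:cd}~(1) give $\cd^\circ(\Gamma)\le2^\nu$. The last statement is Theorem~\ref{thm:KO}.
\end{proof}

\section{Symbols and Clifford systems for the classical groups}\label{sec:classical}

In this section we construct the symbols for the upper bounds and the subgroups $Spin(n,1)$ for the lower bounds. Both come from the chain of symmetric spaces familiar from Bott periodicity \cite[\S24]{Mi}.

Table~\ref{tab:chain} gives the usual matrix model $P$ of $\p$ for each classical group. The singular values of $A\in P$ are the absolute values of the eigenvalues of the corresponding element of $\p$ in the standard representation. The last column defines a linear map $J\colon P\oplus\R\to P'$, where $P'$ is the model in the row above.

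\begin{table}[ht]
\footnotesize
\begin{tabular}{c|c|c|c}
$e$&group&$P$ (matrices of size $m$)&$J(A,t)$\\\hline
$0$&$O(m,m)$&real&\\
$1$&$O(m,\C)$&real skew-symmetric&$A+t$\\
$2$&$O^*(2m)$&complex skew-symmetric&$x\mapsto A\bar x+tix$ on $\C^m=\R^{2m}$\\
$3$&$GL(m,\HA)$&quaternionic Hermitian&$x\mapsto Axj+txk$ on $\HA^m=\C^{2m}$\\
$4$&$Sp(m,m)$&quaternionic&$\left(\begin{smallmatrix}t&A\\A^*&-t\end{smallmatrix}\right)$\\
$5$&$Sp(m,\C)$&quaternionic skew-Hermitian&$A+t$\\
$6$&$Sp(m,\R)$&complex symmetric&$Aj+ti$\\
$7$&$GL(m,\R)$&real symmetric&$A+ti$\\\hline
$0$&$U(m,m)$&complex&\\
$1$&$GL(m,\C)$&complex Hermitian&$A+ti$
\end{tabular}
\medskip
\caption{The real and the complex chain. In row $3$, a complex skew-symmetric matrix $A'$ is identified with the antilinear map $x\mapsto A'\bar x$.}\label{tab:chain}
\end{table}

Call $A_1,\dots,A_n\in P$ a \emph{Clifford system} if $A_i^*A_l+A_l^*A_i=2\delta_{il}$. Equivalently, the corresponding elements of $\p$ are anticommuting involutions in the standard representation.

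\begin{lemma}\label{lem:chain}
In each row with $e\ge1$, put $I=J(0,1)$.
\begin{enumerate}
\item $J$ is equivariant under the maximal compact subgroup. The singular values of $J(A,t)$ are the numbers $\sqrt{s^2+t^2}$, with $s$ a singular value of $A$.
\item $J(P,0)=\{A'\in P'\mid A'^*I+I^*A'=0\}$.
\item Any member of a Clifford system of length at least $2$ in $P'$ is conjugate to $I$ under the maximal compact subgroup of the group in the row above.
\end{enumerate}
\end{lemma}

\begin{proof}
The equivariance and (2) are read off from the table. For example, in row $3$, a real-linear map that anticommutes with the right multiplications by $i$ and $k$ has the form $x\mapsto Axj$, and it is skew exactly when $A$ is Hermitian. Since $I$ is unitary, (2) gives $J(A,t)^*J(A,t)=J(A,0)^*J(A,0)+t^2$, which proves (1).

A member of a Clifford system is unitary. So (3) consists of the normal forms of unitary matrices, of orthogonal complex structures, of quaternionic structures, of Hermitian involutions, of skew-Hermitian unitary quaternionic matrices, and of symmetric unitary matrices. A Hermitian involution that anticommutes with another one has eigenspaces of equal dimension, as required in row~$4$.
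\end{proof}

Let $G$ be as in Table~\ref{tab:X}. In Type~I, let $\Omega\subset\p$ be the set of elements that are invertible in the standard representation. In Type~II, let $\Omega$ be the set of Hermitian matrices in $\p$ whose eigenvalues $\lambda_1\ge\dots\ge\lambda_{2N}$ satisfy $\lambda_N>\lambda_{N+1}$.

\begin{proposition}\label{prop:upper}
Every torsion-free $\Omega$-divergent subgroup $\Gamma$ of $G$ satisfies $\cd^\circ(\Gamma)\le\rho^+(X)$. If $\Gamma$ is the fundamental group of a closed aspherical smooth manifold $W$, then $\dim W\le\rho(X)$.
\end{proposition}

\begin{proof}
Compose the maps $J$ from the row of $G$ up to the top of its chain. The size doubles in rows $2$, $3$ and $4$ of the real chain and is unchanged otherwise. So we get a $K$-equivariant linear map from $P\oplus\R^e$ to the matrices of size $M$ over $\KK$, with $(\KK,M,e)$ as in Table~\ref{tab:X}. In Type~II, precede it by
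\[A\longmapsto A-\tfrac12(\lambda_N(A)+\lambda_{N+1}(A)),\]
which is continuous, odd and $K$-equivariant, and has invertible values on $\Omega$. By Lemma~\ref{lem:chain}~(1), the result is an odd symbol for the reductive group $G\times\R^e$, invertible on
\[\Omega'=\{(v,t)\in\p\oplus\R^e\mid v\in\Omega\text{ or }t\ne0\}.\]
The complement of $\Omega'$ is $(\p\smallsetminus\Omega)\times\{0\}$, so $\Gamma\times\Z^e$ is $\Omega'$-divergent. Apply Corollary~\ref{cor:bound} to this group, using Lemma~\ref{lem:cd}~(3) or the manifold $W\times(S^1)^e$.
\end{proof}

The next statement is contained in \cite{KaTo}. We need its explicit form.

\begin{lemma}\label{lem:clifford}
Let $n=\rho(X)\ge2$. Then $\p$ contains a Clifford system of length $n$. Any such system generates the Lie algebra of the image of a homomorphism $\varphi\colon Spin(n,1)\to G$, and $Spin(n,1)$ acts properly on $X$ via $\varphi$.
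\end{lemma}

\begin{proof}
The matrices of size $M$ over $\KK$ contain a Clifford system of length $\rho_\KK(M)$, by the classical theorem of Hurwitz, Radon and Eckmann (see \cite{ALP}). By Lemma~\ref{lem:chain}, each step down the chain costs one member. This leaves $n$ members. In Type~II they are traceless, since they anticommute.

Anticommuting involutions $\gamma_1,\dots,\gamma_n\in\p$ generate a copy of $\mathfrak{spin}(n,1)$ with Cartan subspace $\R\gamma_1$. By Kobayashi's criterion \cite[Thm.~4.1]{Ko89}, the action is proper unless $\gamma_1$ is conjugate into $\p\cap\mathfrak h$. If $H$ is a product of two special linear groups, an odd number of the eigenvalues of any element of $\p\cap\mathfrak h$ add up to zero. In the other cases every element of $\p\cap\mathfrak h$ is singular. Neither holds for $\gamma_1$, whose eigenvalues are $\pm1$.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

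We first translate properness into divergence, and then construct the Zariski-dense groups.

\subsection{Upper bounds}

\begin{lemma}\label{lem:proper}
A discrete subgroup acting properly on $G/H$ is $\Omega_H$-divergent, where $\Omega_H=\p\smallsetminus\Ad(K)(\p\cap\mathfrak h)$.
\end{lemma}

\begin{proof}
If $v\notin\Omega_H$ and $\exp v\in C\gamma C$, then $\gamma\in C^{-1}KHKC^{-1}$. By properness, only finitely many $\gamma\in\Gamma$ lie in this set.
\end{proof}

Together with Corollary~\ref{cor:bound}, this proves Theorem~\ref{thm:introK}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Divergence passes to subgroups. By Proposition~\ref{prop:upper}, it is enough to show that $\Gamma$ is $\Omega$-divergent.

In Type~I, the weights of a Cartan subspace in the standard representation are $\pm t_1,\dots,\pm t_\ell$. A Cartan subspace of $H$ is the hyperplane $t_\ell=0$, and the Weyl group contains all permutations of the $t_i$. Hence $\Omega_H=\Omega$, and Lemma~\ref{lem:proper} applies.

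In Type~II, we use the following standard consequence of Zariski-density (cf.\ \cite{AMS,Be}): there are a finite set $\Sigma\subset\Gamma$ and $c>0$ such that for all $g,g'\in G$ some $s\in\Sigma$ satisfies
\begin{equation}\label{eq:add}
\|\mu(gsg')-\mu(g)-\mu(g')\|\le c.
\end{equation}
To see this, let $\F$ be the ground division algebra, let $\varpi_i$ be the real exterior power of $\F^{2N}$ of degree $i\dim_\R\F$, and let $e_i$ be the unit vector given by the first $i$ coordinates. Write $g=k_0ak_1$ and $g'=k_2a'k_3$ in the Cartan decomposition. Then
\[
|\langle\varpi_i(k_1sk_2)e_i,e_i\rangle|\le\frac{\|\varpi_i(gsg')\|}{\|\varpi_i(g)\|\,\|\varpi_i(g')\|}\le\|\varpi_i(s)\|.
\]
For each $(k_1,k_2)$, Zariski-density gives $s\in\Gamma$ for which the left-hand side is non-zero for all $i$. Compactness of $K\times K$ now yields $\Sigma$ and $c$.

Suppose that $\mu_N(\gamma)-\mu_{N+1}(\gamma)$ stays bounded along an infinite sequence in $\Gamma$. Apply \eqref{eq:add} to $g=\gamma$ and $g'=\gamma^{-1}$. The vector $\mu(\gamma)+\mu(\gamma^{-1})$ has entries $\mu_i(\gamma)-\mu_{2N+1-i}(\gamma)$. So the Cartan projections of the elements $\gamma s\gamma^{-1}$ tend to infinity at bounded distance from the set of vectors
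\[(t_1,\dots,t_{N-1},0,0,-t_{N-1},\dots,-t_1),\qquad t_1\ge\dots\ge t_{N-1}\ge0.\]
For each $H$ of Type~II, these vectors belong to $\mu(H)$. Hence infinitely many elements of $\Gamma$ lie in $CHC$ for some compact $C$, which contradicts properness. Thus $\mu_N-\mu_{N+1}\to\infty$ on $\Gamma$. Multiplication by elements of a compact set changes $\mu$ by a bounded amount, so $\Gamma$ is $\Omega$-divergent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spaceform}]
Here $\p=\Hom(\R^{q+1},\R^p)$, and $\Omega_H$ is the set of injective maps. Apply Theorem~\ref{thm:mod2} to the identity map of $\p$. For $q=1$ or $3$, the number $\binom{q+k}{k}$ is odd when $q+1$ divides $k$, so we may take $k=(q+1)\lfloor p/(q+1)\rfloor$. This value is attained by cocompact lattices in $SU(\lfloor p/2\rfloor,1)$ and $Sp(\lfloor p/4\rfloor,1)$, respectively. These groups act properly by \cite[Thm.~4.1]{Ko89}, since their Cartan subspaces are spanned by injective maps.
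\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anosov}]
A $P_N$-Anosov subgroup is hyperbolic, and $\mu_N-\mu_{N+1}\to\infty$ on it. Proposition~\ref{prop:upper} gives $\cd^\circ(\Gamma)\le2\ord_2(N)+3$. Use Lemma~\ref{lem:cd}~(2) and the isomorphism $H^j(\Gamma;\Z\Gamma)\cong\check H^{j-1}(\partial\Gamma;\Z)$, $j\ge2$, of \cite{BM}. The cocompact lattices of the group $Spin(n,1)$ of Lemma~\ref{lem:clifford} are $P_N$-Anosov, and they show that the range is optimal.
\end{proof}

\subsection{Zariski-dense discontinuous groups}

Let $G$ be Zariski-connected and reductive, let $n\ge2$, and let $Spin(n,1)$ act properly on $X=G/H$ via $\varphi\colon Spin(n,1)\to G$. We use two known results.

\begin{fact}[{Kassel \cite[Thms.~1.3 and 1.4]{Ka12}}]\label{fact:kassel}
Let $\Gamma$ be a torsion-free convex cocompact subgroup of $Spin(n,1)$. Every homomorphism $\Gamma\to G$ close enough to $\varphi|_\Gamma$ is injective, and its image is a discontinuous group for $X$.
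\end{fact}

\begin{fact}[{Kannaka--Kobayashi \cite[Thm.~5.9]{KK}}]\label{fact:KK}
Let $\g^\varphi$ be the Lie subalgebra of $\g$ generated by $d\varphi(\mathfrak{spin}(n,1))$ and the centralizer of $d\varphi(\mathfrak{spin}(n-1,1))$. If $\g^\varphi=\g$, then $X$ has a Zariski-dense discontinuous group isomorphic to a cocompact lattice of $Spin(n,1)$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:lower}~(1)]
Take $\varphi$ from Lemma~\ref{lem:clifford}. A torsion-free cocompact lattice of $Spin(n,1)$ has non-zero $n$-th Betti number, so $\delta^\circ(X)\ge n$.

Let $\Gamma_0$ be a torsion-free cocompact lattice in the identity component of $Spin(n-1,1)$. Its domain of discontinuity in $S^{n-1}$ contains a ball disjoint from its translates. Choose a Schottky group $\Gamma_1$ of rank $\dim G$ whose defining balls lie in that ball. By Klein's combination theorem, $\Gamma_0*\Gamma_1$ is a convex cocompact subgroup of $Spin(n,1)$. Its $(n-1)$-th Betti number is non-zero.

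The elements of $G$ that generate a Zariski-dense subgroup of a maximal torus are dense in $G$. Perturb the images of the free generators of $\Gamma_1$ to such elements one at a time, each outside the Zariski-closure of the group generated by the previous ones, as long as that closure is proper. These closures are Zariski-connected, so their dimensions increase until they reach $\dim G$. By Fact~\ref{fact:kassel}, we obtain a Zariski-dense discontinuous group isomorphic to $\Gamma_0*\Gamma_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}~(2)]
Write $N=N_1k$ with $N_1$ a power of $2$ and $k\ge3$ odd. Let $G_1$ be the group of the same family with parameter $N_1$. It has the same number $n$, so Lemma~\ref{lem:clifford} gives a Clifford system $\gamma_1,\dots,\gamma_n$ in $\g_1$.

There is a real algebra $\mathcal A$ with an involutive anti-automorphism $\dagger$ whose skew elements form $\g_1$, up to center. In Type~I it is the matrix algebra with the adjoint for the defining form. In Type~II it is the product of the matrix algebra and its opposite, with the exchange of factors. The $\gamma_i$ are anticommuting involutions in $\mathcal A$. The Lie algebra $\g$ is the derived algebra of the skew elements of $M(k,\mathcal A)$, and it is simple. Let $\varphi$ be defined by the Clifford system
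\[
\tilde\gamma_i=\diag(\gamma_i,\dots,\gamma_i)\quad(i<n),\qquad\tilde\gamma_n=\diag(-\gamma_n,\gamma_n,\dots,\gamma_n).
\]
The action is proper by Lemma~\ref{lem:clifford}. By Fact~\ref{fact:KK}, it remains to show that $\g^\varphi=\g$.

For $a\in\mathcal A$ and $r\ne s$, put $a_{rs}=aE_{rs}-a^\dagger E_{sr}$, where the $E_{rs}$ are the matrix units. Let $\mathcal R_{rs}=\{a\mid a_{rs}\in\g^\varphi\}$. Since $\tilde\gamma_1,\dots,\tilde\gamma_{n-1}$ generate $\mathfrak{spin}(n-1,1)$, each $\mathcal R_{rs}$ contains the commutant of $\gamma_1,\dots,\gamma_{n-1}$, and in particular $1$. For distinct $r,s,t$ we have
\[[a_{rs},a'_{st}]=(aa')_{rt}.\]
As $k\ge3$, it follows that all the $\mathcal R_{rs}$ are equal to one subalgebra $\mathcal R$ of $\mathcal A$. Moreover,
\[[\tilde\gamma_n,1_{12}]=-2(\gamma_n)_{12},\qquad[\tilde\gamma_i,(\gamma_n)_{12}]=2(\gamma_i\gamma_n)_{12}\quad(i<n).\]
Hence $\mathcal R$ contains every $\gamma_i$.

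Let $n'$ be the even one of $n-1$ and $n$. The Clifford algebra $\mathcal C$ generated by $\gamma_1,\dots,\gamma_{n'}$ is central simple over $\R$, so $\mathcal A$ is generated by $\mathcal C$ and its commutant. Both lie in $\mathcal R$, and therefore $\mathcal R=\mathcal A$. Finally, the span of all the $a_{rs}$ is normalized by the diagonal skew matrices, so it generates a non-zero ideal of $\g$. Thus $\g^\varphi=\g$.
\end{proof}

Theorem~\ref{thm:intro} is the case $p=N-1$ of the first two rows of Table~\ref{tab:X}.

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Suppose $\rho(X)\le2$. If $\KK=\R$, then $\rho(M)\le9$, so $\ord_2M\le4$. Hence $\rho^+(X)=\rho(X)$ in all cases, and Theorem~\ref{thm:upper} gives $\delta_Z^\circ(X)\le2$.

Suppose $\rho(X)\ge3$. Theorem~\ref{thm:lower} applies unless $\rho(X)=3$ and $N$ is a power of $2$. In that case $G$ is one of
\[SL(2,\C),\quad Sp(1,\C),\quad Sp(2,\R),\quad SL(4,\R),\quad SO(4,\C).\]
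For the first four groups, $d\varphi$ is the standard inclusion of $\mathfrak{so}(3,1)$ in $\mathfrak{so}(3,q)$, with $q=1,1,2,3$. For the last, it is the inclusion of one simple factor. So a complement of $\mathfrak{so}(3,1)$ in $\g$ is a sum of trivial and vector representations, each generated by an $\mathfrak{so}(2,1)$-fixed vector. Hence $\g^\varphi=\g$, and Fact~\ref{fact:KK} applies.
\end{proof}

\subsection{Some remaining questions}

\begin{question}
Is $\cd^\circ(\Gamma)=\cd_\R(\Gamma)$ for every torsion-free Anosov subgroup $\Gamma$?
\end{question}

\begin{question}
Can $\rho^+(X)$ be replaced by $\rho(X)$ in Theorem~\ref{thm:upper}~(1)? Among the spaces of Theorem~\ref{thm:intro}~(2), the first open case is $N=32$, where $10\le\delta^\circ(X)\le12$.
\end{question}

\begin{question}
When $N$ is a large power of $2$, is $\delta^\circ_Z(X)=\rho(X)-1$?
\end{question}

\end{document}
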